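\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{\textbf{Remarks}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Stokes semigroup in rough planar domains]{On the $L^{\infty}$-estimates of the Stokes semigroup in two-dimensional domains without boundary regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 35K90, 31A15}
\keywords{Stokes semigroup, $L^{\infty}$-estimates, exterior domains, capacity}

\begin{abstract}
We show that the Stokes semigroup on $L^\infty_\sigma$ is bounded and analytic of angle $\pi/2$ in every finitely connected planar domain, bounded or not, with no assumption on the boundary. The bound is universal for simply connected domains and for the exterior of a connected compact set. Outside an arbitrary compact set of diameter $D$ we prove $\|S(t)\|\le C(1+Dt^{-1/2})$ with an absolute constant. The underlying resolvent estimate is optimal, and with infinitely many obstacles the semigroup can be unbounded as $t\to0$. These results extend theorems of Abe for exterior $C^3$-domains and of Geng and Shen for Lipschitz domains. The proof combines a maximum principle for the stream function with a comparison between solenoidal and ordinary capacity.
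\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an open subset of $\R^2$. We study the Stokes system
\begin{equation}\label{stokes}
\begin{aligned}
\partial_tv-\Delta v+\nabla q=0,\quad \dv v&=0 &&\text{in }\Omega\times(0,\infty),\\
v&=0 &&\text{on }\partial\Omega\times(0,\infty),\\
v&=v_0 &&\text{on }\Omega\times\{t=0\},
\end{aligned}
\end{equation}
and its resolvent problem
\begin{equation}\label{res}
\lambda v-\Delta v+\nabla q=f,\quad \dv v=0\quad\text{in }\Omega,\qquad v=0\quad\text{on }\partial\Omega,
\end{equation}
for data in the space $L^\infty_\sigma$ of bounded solenoidal fields. The solution operators are written $S(t)$ and $R(\lambda)=(\lambda-A)^{-1}$, and $\|\cdot\|$ is the operator norm on $L^\infty_\sigma$. Let $\Sigma_\theta=\{z\ne0:|\arg z|<\theta\}$. One calls $S(t)$ a bounded analytic semigroup of angle $\pi/2$ if it is holomorphic and bounded in $\Sigma_\theta$ for every $\theta\in(0,\pi/2)$. This amounts to the estimate
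\begin{equation}\label{sect}
\|R(\lambda)\|\le\frac{C}{|\lambda|},\qquad\lambda\in\Sigma_{\theta+\pi/2},
\end{equation}
for every such $\theta$; see \cite{Lu}.

In smooth planar exterior domains, the $L^p$-version of \eqref{sect} for $1<p<\infty$ is due to Borchers and Varnhorn \cite{BV}. Analyticity on $L^\infty_\sigma$ was discovered by Abe and Giga \cite{AG1,AG2} for bounded and exterior $C^3$-domains, and the angle was determined in \cite{AGH}. Smooth sector-like domains are treated in \cite{AGSS}. In dimensions $n\ge3$, large time bounds for smooth exterior domains were obtained in \cite{Mar,HM,BH}, and Shen \cite{Sh} has recently proved \eqref{sect} for bounded Lipschitz domains in $\R^3$. In the plane, the strongest results that we know are the following.

\begin{thm}[$C^3$ and Lipschitz boundaries \cite{Abe,GS}]\label{known}
\leavevmode

\noindent{\rm(i) (Abe)} The estimate \eqref{sect} holds in exterior $C^3$-domains in $\R^2$.

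\noindent{\rm(ii) (Geng--Shen)} It holds in bounded Lipschitz domains in $\R^2$. In exterior Lipschitz domains it holds for sufficiently large $|\lambda|$.
\end{thm}

Geng and Shen point out that their theorem leaves open whether the semigroup is bounded in an exterior Lipschitz domain. In both parts the constant depends on the regularity of $\partial\Omega$.

The natural hope is that \eqref{sect} holds in every planar exterior domain, that is, in every domain with compact complement. We show that it does hold whenever there are finitely many obstacles, however irregular, and that it fails in general. We also find the optimal substitute.

Put $K=\R^2\setminus\Omega$. Let $K_0\cup\{\infty\}$ be the component of $K\cup\{\infty\}$ in the Riemann sphere that contains $\infty$. The other components are the \emph{holes} of $\Omega$. We denote their union by $K'$ and set
\[
D=\operatorname{diam}K'\qquad(D=0\text{ if there is no hole}).
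\]
For an exterior domain, $K_0=\emptyset$ and $D=\operatorname{diam}K$. If there are finitely many holes $K_1,\dots,K_N$, let $\delta>0$ be the least distance between two of the non-empty sets among $K_0,\dots,K_N$, with $\delta=\infty$ if at most one is non-empty. The space $L^\infty_\sigma$ and the operator $R(\lambda)$ are defined in Section 2. For the domains of Theorem \ref{known}, $L^\infty_\sigma$ is the usual space.

\begin{thm}[Finitely connected domains]\label{finite}
Let $\Omega\subset\R^2$ be an open set with $N<\infty$ holes, and let $\theta\in(0,\pi/2)$. There is a constant $C$ depending only on $\theta$ and $N$ such that
\begin{equation}\label{main1}
\|R(\lambda)f\|_{\infty}\le\frac{C}{|\lambda|}\Big(1+\frac D\delta\Big)\|f\|_{\infty},\qquad\lambda\in\Sigma_{\theta+\pi/2},\ f\in L^\infty_\sigma .
\end{equation}
Hence $S(t)$ is a bounded analytic semigroup of angle $\pi/2$ on $L^\infty_\sigma$. If $\Omega$ is simply connected, or is the complement of a connected compact set, the bound depends on $\theta$ alone.
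\end{thm}

This contains Theorem \ref{known} and settles the planar case of the question left open in \cite{GS}. Slits, cusps, fractal boundaries and outlets to infinity are allowed. The next theorem shows that the large time estimate of \cite{Abe} needs no hypothesis at all on the obstacle.

\begin{thm}[Arbitrary obstacles]\label{general}
Let $\Omega\subset\R^2$ be an open set with $D<\infty$, for instance any exterior domain, and let $\theta\in(0,\pi/2)$. There is a constant $C$ depending only on $\theta$ such that
\begin{align}
\|\lambda R(\lambda)\|&\le C\big(1+D|\lambda|^{1/2}\big),&&\lambda\in\Sigma_{\theta+\pi/2},\label{main2}\\
\|S(t)\|+|t|\,\|AS(t)\|&\le C\big(1+D|t|^{-1/2}\big),&&t\in\Sigma_\theta.\label{main3}
\end{align}
\end{thm}

The growth in \eqref{main2} cannot be improved, either uniformly or for a fixed domain.

\begin{thm}[Optimality]\label{sharp}
\leavevmode

\noindent{\rm(i)} There is an absolute constant $c>0$ with the following property. If $D_0,\lambda>0$ and $D_0\lambda^{1/2}\ge1/c$, then some smooth exterior domain with two holes and $D\le D_0$ satisfies $\|\lambda R(\lambda)\|\ge cD_0\lambda^{1/2}$.

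\noindent{\rm(ii)} Let $\kappa$ be a positive function with $\kappa(\lambda)\to0$ as $\lambda\to\infty$. There is an exterior domain with countably many holes such that
\[
\limsup_{\lambda\to+\infty}\frac{\|\lambda R(\lambda)\|}{\kappa(\lambda)\lambda^{1/2}}=\infty .
\]
In particular, there is an exterior domain in which \eqref{sect} fails and $\sup_{0<t<1}\|S(t)\|=\infty$.
\end{thm}

One step of the proof has a consequence of independent interest. Let $L^2_\sigma$ and $H^1_{0,\sigma}$ be the closures in $L^2$ and $H^1$ of the space $C^\infty_{c,\sigma}$ of smooth solenoidal fields with compact support in $\Omega$. Let $A_2$ be the Stokes operator on $L^2_\sigma$, defined by the Dirichlet form on $H^1_{0,\sigma}$.

\begin{thm}[Agmon inequality]\label{agmon}
There is an absolute constant $C$ such that, for every open set $\Omega\subset\R^2$ and every $v$ in the domain of $A_2$,
\[
\|v\|_\infty^2\le C\|v\|_2\|A_2v\|_2 .
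\]
\end{thm}

Xie \cite{Xie} proved domain-independent inequalities of this kind for the Dirichlet Laplacian. For their conjectured Stokes analogues see Heywood \cite{He}. We do not address the best constant or the three-dimensional case.

Let us outline the argument. By scaling we take $|\lambda|=1$, and we write $v=\nabla^\perp\psi$ and $f=\nabla^\perp\phi$. The pressure is never estimated. Instead we treat large and small scales separately.

At scales larger than one we bound $\lambda\psi-\phi$. Up to a bounded error this function is harmonic away from $K$, so a maximum principle reduces the problem to a layer around $K$. In that layer, an energy estimate with a logarithmic cut-off gains a small factor. This is a quantitative Liouville theorem, and it takes the place of the Stokes paradox in \cite{Abe}. The result is a uniformly local $H^1$-bound for $v$.

At scales smaller than one we must pass from $H^1$ to $L^\infty$ near an arbitrary closed set. For the biharmonic Dirichlet problem, where $\psi=0$ on $K$, Mayboroda and Maz'ya \cite{MM} proved boundedness of $\nabla\psi$ by weighted positivity. We follow that idea, using Miranda's function $|\nabla\psi|^2-\psi\Delta\psi$ \cite{Mi}. The new difficulty is that a stream function takes different constants on different holes, so $\psi\log|x|$ is not an admissible test function. We repair the logarithm by composing it with maps that are locally constant near $K$. Lemma \ref{capacity} shows that the cost of such a map is controlled by the ordinary capacity. Solenoidal cut-offs of this type are familiar in homogenization for unions of small particles \cite{Al,GH}; here they are needed for all compact sets.

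Section 2 defines the resolvent and proves uniqueness. Section 3 contains the capacity estimate, the local maximum estimate and the proof of Theorem \ref{agmon}. Theorems \ref{finite} and \ref{general} are proved in Section 4, and Theorem \ref{sharp} in Section 5.

\section{Stream functions and the resolvent on $L^\infty_\sigma$}

All functions are defined on the whole plane. We write $(\cdot,\cdot)$ for the inner product of $L^2(\R^2)$, $\nabla^\perp=(\partial_2,-\partial_1)$ and $B_r=B(0,r)$. For a disc $B$, $tB$ is the concentric disc with $t$ times the radius. In this section $D<\infty$, and constants may depend on $\theta$.

We call a function \emph{flat} on a set if its gradient vanishes in a neighbourhood of that set. Let $\T$ be the space of all $\eta\in C_c^\infty(\R^2)$ that are flat on $K$. Then $C^\infty_{c,\sigma}=\nabla^\perp\T$. Each $\eta\in\T$ vanishes near $K_0$ and is constant near each hole. For $k=1,2$, let $X^k$ be the closure of $\T$ in $H^k_{\loc}(\R^2)$. It contains the constants if $K_0=\emptyset$. We define
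\[
L^\infty_\sigma=\{\nabla^\perp\phi:\ \phi\in X^1,\ \nabla\phi\in L^\infty\}.
\]
These fields vanish almost everywhere on $K$.

We shall use the following Poincar\'e inequality. If a smooth function $u$ has a zero on each circle $\partial B(x,s)$ with $r/2<s<r$, then
\begin{equation}\label{poin}
\|u\|_{L^2(B(x,r))}\le Cr\|\nabla u\|_{L^2(B(x,r))}.
\end{equation}
Indeed, integration along the circles bounds $u$ in the annulus, and the usual Poincar\'e inequality does the rest.

\begin{lem}[Bounded solenoidal fields]\label{space}
A Lipschitz function $\phi\in X^1$ vanishes on $K_0$ and is constant on each hole. If there are finitely many holes, every Lipschitz function with these two properties belongs to $X^1$.
\end{lem}

\begin{proof}
Let $E$ be $K_0$ or a hole with more than one point, and let $x\in E$. All small circles about $x$ meet $E$. Take $\eta_j\in\T$ with $\eta_j\to\phi$, and let $c_j$ be the value of $\eta_j$ on $E$. By \eqref{poin}, $c_j$ converges to some $c$, and $\|\phi-c\|_{L^2(B(x,r))}\le Cr^2\|\nabla\phi\|_\infty$ for small $r$. Thus $\phi(x)=c$, and $c=0$ if $E=K_0$.

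For the converse let $\phi$ be real. Let $\Phi_\varepsilon(0)=0$, let $\Phi_\varepsilon'=0$ within distance $\varepsilon$ of the finite set $\phi(K)$, and let $\Phi_\varepsilon'=1$ elsewhere. Then $\Phi_\varepsilon(\phi)$ is flat on $K$, vanishes near $K_0$, and tends to $\phi$ in $H^1_{\loc}$. It remains to cut off at infinity and mollify.
\end{proof}

The lemma shows that $L^\infty_\sigma$ is closed in $L^\infty$. For a bounded or exterior Lipschitz domain, it also shows that $L^\infty_\sigma$ consists of all bounded divergence-free fields with zero normal trace, as in \cite{Abe,GS}.

For $\lambda\in\Sigma_{\theta+\pi/2}$ put
\[
a(\psi,\eta)=(\Delta\psi,\Delta\eta)+\lambda(\nabla\psi,\nabla\eta).
\]
When $|\lambda|=1$, we have $|a(\eta,\eta)|\ge c\|\nabla\eta\|_{H^1}^2$ for $\eta\in H^2(\R^2)$. Let $Y$ be the set of sums $b+z$ with $b\in L^\infty$, $z\in H^1_{\loc}$ and $\nabla z\in L^2$. Given $f=\nabla^\perp\phi\in L^\infty_\sigma$, we call $v=\nabla^\perp\psi$ a \emph{solution} of \eqref{res}, and write $v=R(\lambda)f$, if
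\begin{equation}\label{weak}
\psi\in X^2,\qquad a(\psi,\eta)=(\nabla\phi,\nabla\eta)\quad\text{for all }\eta\in\T,\qquad \lambda\psi-\phi\in Y .
\end{equation}
The identity is the usual weak form of \eqref{res}. The last condition is void for bounded $\Omega$. In general it excludes flows driven by a pressure gradient at infinity. If $f$ also lies in $L^2_\sigma$, then $(\lambda-A_2)^{-1}f$ satisfies \eqref{weak}. The quantities $\|\lambda R(\lambda)\|$, $D|\lambda|^{1/2}$ and $\delta|\lambda|^{1/2}$ are invariant under $(\Omega,\lambda)\mapsto(s\Omega,s^{-2}\lambda)$, so we may always assume $|\lambda|=1$.

\begin{lem}[Caccioppoli inequality]\label{cacc}
Let $|\lambda|=1$, $w\in H^2_{\loc}$ and $g\in L^2_{\loc}$. Let $\zeta\in C_c^\infty$ satisfy $0\le\zeta\le1$ and $|\nabla\zeta|\le1$. If $a(w,\zeta^4w)=(g,\Delta(\zeta^4w))$, then
\[
\|\zeta^2\Delta w\|_2+\|\zeta^2\nabla w\|_2\le C\|\zeta^2g\|_2+C\big\|(|\nabla\zeta|+|\nabla^2\zeta|)w\big\|_2 .
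\]
\end{lem}

\begin{proof}
Call the left-hand side $I$ and the two norms on the right $G$ and $W$. Put $J=\|\zeta|\nabla\zeta|\nabla w\|_2$. An integration by parts gives $J^2\le IW+CJW$, so $J^2\le C(IW+W^2)$. We have $\Delta(\zeta^4w)=\zeta^2(\zeta^2\Delta w+e)$, where
\[
e=8\zeta\nabla\zeta\cdot\nabla w+(4\zeta\Delta\zeta+12|\nabla\zeta|^2)w,\qquad\|e\|_2\le C(J+W).
\]
Since $|s+\lambda t|\ge c(s+t)$ for $s,t\ge0$, the hypothesis yields $cI^2\le(G+I)\|e\|_2+GI+4IW$. Young's inequality completes the proof.
\end{proof}

For $L\ge100$ we use the cut-off $\zeta_L(x)=\zeta_*(\log|x|/\log L)$. Here $\zeta_*$ is smooth and decreasing, equals $1$ on $(-\infty,1/2]$, vanishes on $[1,\infty)$, and satisfies $|\zeta_*'|\le4$. Thus $\zeta_L=1$ in $B_{\sqrt L}$, $\zeta_L=0$ outside $B_L$, $|\nabla\zeta_L|\le1$, and
\begin{equation}\label{logcut}
|\nabla\zeta_L|+|\nabla^2\zeta_L|\le\frac{C}{|x|\log|x|},\qquad\int\big(|\nabla\zeta_L|+|\nabla^2\zeta_L|\big)^2\dd x\le\frac C{\log L}.
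\end{equation}

\begin{lem}[Uniqueness]\label{unique}
The problem \eqref{res} has at most one solution. If this solution is zero, then $f=0$.
\end{lem}

\begin{proof}
Every $w\in Y$ satisfies $\int_{|x|>2}|w|^2(|x|\log|x|)^{-2}\dd x<\infty$, by the two-dimensional Hardy inequality. Hence $\|(|\nabla\zeta_L|+|\nabla^2\zeta_L|)w\|_2\to0$ as $L\to\infty$. For large $L$, $\zeta_L=1$ near $\overline{K'}$, so multiplication by $\zeta_L$ preserves $\T$.

The difference $w$ of the stream functions of two solutions lies in $X^2\cap Y$ and satisfies $a(w,\zeta_L^4w)=0$. Lemma \ref{cacc} gives $\nabla w=0$. If the solution is zero, then $\phi\in X^1\cap Y$ and $(\nabla\phi,\nabla(\zeta_L^2\phi))=0$. Therefore $\|\zeta_L\nabla\phi\|_2\le2\|\phi\nabla\zeta_L\|_2\to0$.
\end{proof}

\section{Capacity and the local maximum estimate}

In this section $\Omega$ is any open set and the constants $C$ are absolute. For a disc $B$ of radius $r$ set
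\[
\|h\|_B=\sum_{j=0}^2r^{j-1}\|\nabla^jh\|_{L^2(B)} .
\]
Then $\|h\|_{L^\infty(B)}\le C\|h\|_B$ and $\|gh\|_B\le C\|g\|_B\|h\|_B$. For $\xi\in C_c^\infty(4B;\R^2)$ put $T_\xi(x)=x-\xi(x)$. There is an absolute constant $\varepsilon_0\in(0,1)$ such that $\|\nabla^2\xi\|_2^2\le\varepsilon_0$ implies $|\xi|\le r/16$ and
\begin{equation}\label{comp}
\|h\circ T_\xi-h\|_B\le C\|\nabla^2\xi\|_2\max_{1\le j\le3}r^j\|\nabla^jh\|_{L^\infty(2B)},\qquad h\in C^3(2B).
\end{equation}
To see this, take $r=1$. The derivatives of order at most two of $h\circ T_\xi-h$ are bounded pointwise by the above maximum times $C(|\xi|+|\nabla\xi|+|\nabla\xi|^2+|\nabla^2\xi|)$, and $H^2$ embeds in $W^{1,4}$.

Fix a smooth radial function $\varrho\ge0$ with integral one, supported in $\{3/4\le|x|\le7/8\}$, and put $\varrho_k(x)=4^k\varrho(2^kx)$. With $\Lambda=\varrho*\log_2|\cdot|$, define $\vartheta(x)=1+\Lambda(x)-\Lambda(2x)$. By Newton's theorem, $\vartheta=1$ for $|x|\le3/8$ and $\vartheta=0$ for $|x|\ge7/8$. Moreover
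\begin{equation}\label{theta}
-\Delta\vartheta=c_0(\varrho_1-\varrho_0),\qquad c_0=2\pi/\log2,
\end{equation}
so $\vartheta$ is radially non-increasing and $0\le\vartheta\le1$. For $B=B(y,r)$ write $\vartheta_B(x)=\vartheta((x-y)/r)$. If $\|\nabla^2\xi\|_2^2\le\varepsilon_0$, then
\begin{equation}\label{corr}
\vartheta_B\circ T_\xi=1\ \text{in }\tfrac5{16}B,\qquad\vartheta_B\circ T_\xi=0\ \text{outside }\tfrac{15}{16}B,\qquad\|\vartheta_B\circ T_\xi-\vartheta_B\|_B\le C\|\nabla^2\xi\|_2 .
\end{equation}

For a compact subset $E$ of a disc $B$, the capacity $\cp(E;B)$ is the infimum of $\|\nabla u\|_2^2$ over $u\in C_c^\infty(B)$ with $u\ge1$ on $E$. One may equally use $u\in H^1_0(B)$ with $u\ge1$ quasi-everywhere on $E$. For the standard properties of capacities and capacitary potentials see \cite{HKM}.

\begin{lem}[Capacity estimate]\label{capacity}
Let $B$ be a disc, let $E\subset\overline B$ be compact, and let $\tau>\cp(E;4B)$. There is $\xi\in C_c^\infty(4B;\R^2)$ such that $T_\xi$ is flat on $E$ and $\|\nabla^2\xi\|_2^2\le C\tau$.
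\end{lem}

The fields $\nabla^\perp\xi^1$ and $\nabla^\perp\xi^2$ are solenoidal and equal to constant unit vectors near $E$. The lemma therefore bounds the Stokes capacity of $E$ by its ordinary capacity.

\begin{proof}
By scaling we may take $B=B_1$, and we may assume $E\ne\emptyset$. Let $G$ be the open $\varepsilon$-neighbourhood of $E$, with $\varepsilon<1$ so small that $\cp(\overline G;B_4)<\tau$. For each disc $B$ of radius at most one whose closure meets $E$, put
\begin{align*}
s(B)&=\inf\big\{\|\nabla^2\xi\|_2^2:\ \xi\in C_c^\infty(4B;\R^2),\ T_\xi\text{ is flat on }E\cap\overline B\big\},\\
\gamma(B)&=\cp\big(\overline G\cap\overline{2B};4B\big).
\end{align*}
By mollification, compactly supported $H^2$-maps are also admissible in $s(B)$. Cutting off an affine map shows that $s(B)\le C_0$. The set $G\cap2B$ contains a disc of $\varepsilon$ times the radius of $B$, so $\gamma(B)\ge c(\varepsilon)>0$. Hence
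\[
\Theta=\sup_Bs(B)/\gamma(B)<\infty .
\]
It suffices to bound $\Theta$ by an absolute constant.

Suppose that $\Theta$ is large. Choose $B$ with $s(B)\ge\Theta\gamma(B)/2$ and write $\gamma=\gamma(B)$. Then
\begin{equation}\label{small}
\Theta\gamma\le2C_0,
\end{equation}
so $\gamma$ is as small as we wish. Rescale the whole configuration so that $B=B_1$. The inequality $s(\cdot)\le\Theta\gamma(\cdot)$ remains valid for smaller discs. We shall prove that $s(B_1)\le C\gamma$, which gives $\Theta\le2C$.

\medskip\noindent\emph{Step 1. An almost flat map.}
Let $U\in H^1_0(B_4)$ be the superharmonic capacitary potential of $\overline G\cap\overline{B_2}$. It is the Green potential of a measure of mass $\gamma$ on $\overline{B_2}$. It satisfies $\|\nabla U\|_2^2=\gamma$, and $U=1$ in $G\cap B_2$. The open set $O=\{U>1/2\}$ contains $E\cap\overline{B_1}$. It lies in $B_{5/2}$, because $U\le C\gamma$ for $|x|\ge5/2$.

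The function $V=\min(2U,1)$ is the Green potential of a measure $\nu\ge0$ of mass $2\gamma$, supported in $\overline{B_{5/2}}\setminus O$. Put
\[
W(x)=\frac1{2\pi}\int\log\frac1{|x-y|}\dd\nu(y),\qquad\Xi(x)=\frac1{2\pi}\int(x-y)\log\frac1{|x-y|}\dd\nu(y).
\]
The difference $W-V$ is the contribution of the regular part of the Green function, so it is $O(\gamma)$ in $C^1(B_4)$. Thus $|W-1|\le C\gamma$ in $O$ and $\|\nabla W\|_{L^2(B_4)}^2\le C\gamma$. We also have $|\Xi|\le C\gamma$ in $B_4$, and
\[
\nabla\Xi=W\,\mathrm{Id}-\frac1{2\pi}\int\frac{(x-y)\otimes(x-y)}{|x-y|^2}\dd\nu(y),\qquad\Delta\Xi=2\nabla W .
\]
It follows that $\|\Xi\|_{H^2(B_3)}^2\le C\gamma$. In $O$, the map $\Xi$ is biharmonic and $|\nabla\Xi-\mathrm{Id}|\le C\gamma$.

Let $Z(x)=x-\chi(x)\Xi(x)$, where $\chi\in C_c^\infty(B_3)$ is a fixed function equal to one in $B_{5/2}$. Put $d(x)=\dist(x,\R^2\setminus O)$. Interior estimates for biharmonic functions give
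\begin{equation}\label{Z}
\|\nabla^2Z\|_2^2\le C\gamma,\qquad|\nabla^jZ|\le C\gamma\,d^{\,1-j}\quad\text{in }O,\quad j=1,2,3 .
\end{equation}

\medskip\noindent\emph{Step 2. A covering.}
Choose a maximal family of points $x_i\in E\cap\overline{B_1}$ for which the discs $B(x_i,d(x_i)/1000)$ are disjoint. The family is finite. Put $r_i=d(x_i)/100\le1/40$ and $B^i=B(x_i,r_i)$. Since $d$ is $1$-Lipschitz, the discs $\frac14B^i$ cover $E\cap\overline{B_1}$. Each $4B^i$ lies in $O$ and meets a bounded number of the $4B^j$, and these have comparable radii.

There is a point $y\notin O$ with $|y-x_i|=100r_i$. By superharmonicity, the mean of $U$ over $B(y,r_i)$ is at most $1/2$. By the Poincar\'e inequality in $101B^i\subset B_4$, the mean $U_i$ of $U$ over $4B^i$ is then at most $1/2+C\gamma^{1/2}\le3/4$. Hence $4(U-U_i)\ge1$ quasi-everywhere on $\overline G\cap\overline{2B^i}$. Multiplying this function by a cut-off, we get $\gamma(B^i)\le C\int_{4B^i}|\nabla U|^2\dd x$. Therefore
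\begin{equation}\label{sum}
\sum_i\gamma(B^i)\le C\gamma .
\end{equation}
Call $B^i$ \emph{thin} if $2\Theta\gamma(B^i)\le\varepsilon_0$, and \emph{thick} otherwise. By \eqref{small} and \eqref{sum}, the number of thick discs is bounded by an absolute constant.

\medskip\noindent\emph{Step 3. Thick discs.}
Let $Q$ be a component of the union of the discs $2B^i$ with $B^i$ thick. It consists of boundedly many discs. Their radii, and the values of $d$ in $Q$, are therefore all comparable to one number $r_Q$. Fix $z_Q\in Q$. By \eqref{Z}, $|Z-Z(z_Q)|\le C\gamma r_Q$ in $Q$. Take $\chi_Q\in C_c^\infty(Q)$ equal to one on the thick discs $B^i\subset Q$, with $|\nabla^j\chi_Q|\le Cr_Q^{-j}$ for $j\le3$. Then
\[
Z_1=Z-\sum_Q\chi_Q\big(Z-Z(z_Q)\big)
\]
is constant on each thick disc and satisfies $\|\nabla^2(Z_1-Z)\|_2^2\le C\gamma^2$. It still obeys \eqref{Z}.

\medskip\noindent\emph{Step 4. Thin discs.}
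From now on the indices run over the thin discs. By the definition of $\Theta$, there is $\xi_i\in C_c^\infty(4B^i;\R^2)$ such that $T_i=T_{\xi_i}$ is flat on $E\cap\overline{B^i}$ and
\[
\|\nabla^2\xi_i\|_2^2\le2\Theta\gamma(B^i)\le\varepsilon_0 .
\]
By \eqref{corr}, $\sigma_i=\vartheta_{B^i}\circ T_i$ is supported in $B^i$ and is flat on all of $E$. Put $\pi_i=\sigma_i\prod_{j<i}(1-\sigma_j)$ and
\[
Z_2=Z_1+\sum_i\pi_i\,(Z_1\circ T_i-Z_1)=Z_1\prod_i(1-\sigma_i)+\sum_i\pi_i\,(Z_1\circ T_i).
\]
Each term of the last sum is flat on $E$. A point of $E\cap\overline{B_1}$ lies either in $\frac14B^i$ for a thin disc, and then the product vanishes near it, or in a thick disc, where $Z_1$ is constant. So $Z_2$ is flat on $E\cap\overline{B_1}$.

Only boundedly many factors of $\pi_i$ differ from one in $B^i$, and they belong to discs of comparable size. Hence $\|\pi_i\|_{B^i}\le C$. By \eqref{comp} and \eqref{Z},
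\[
\big\|\nabla^2\big(\pi_i(Z_1\circ T_i-Z_1)\big)\big\|_2\le Cr_i^{-1}\|Z_1\circ T_i-Z_1\|_{B^i}\le C\gamma\|\nabla^2\xi_i\|_2 .
\]
The supports have bounded overlap. So \eqref{sum} and \eqref{small} give
\[
\|\nabla^2(Z_2-Z_1)\|_2^2\le C\gamma^2\,\Theta\gamma\le C\gamma^2 .
\]
The map $x-Z_2(x)$ has compact support in $B_4$. We conclude that $s(B_1)\le\|\nabla^2Z_2\|_2^2\le C\gamma$.
\end{proof}

\begin{prop}[Local maximum estimate]\label{local}
Let $x_0\in\Omega$, $B=B(x_0,1)$ and $F\in L^2(B)$. Let $\psi$ be a limit in $H^2(B)$ of smooth functions that are flat on $K$. Assume that $(\Delta\psi,\Delta\eta)=(F,\nabla\eta)$ for all $\eta\in\T$ supported in $B$. Then
\[
|\nabla\psi(x_0)|\le C\big(\|\nabla\psi\|_{H^1(B)}+\|F\|_{L^2(B)}\big).
\]
\end{prop}

\begin{proof}
By interior regularity, $\psi$ is $H^3$, and hence $C^1$, near $x_0$. We may assume that $\psi$ and $F$ are real, that $x_0=0$ and $\psi(0)=0$, and that the two norms on the right are at most one. For $k\ge1$ put
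\[
r_k=2^{-k},\qquad\mathcal A_k=\{r_k/8<|x|<2r_k\},\qquad e_k=\|\nabla^2\psi\|_{L^2(\mathcal A_k)}^2+2^{-k},
\]
and let $m_k$ be the mean of $\nabla\psi$ over $\mathcal A_k$. Then $\sum e_k\le C$ and $m_k\to\nabla\psi(0)$. The Poincar\'e inequality gives $|m_1|+|m_{k+1}-m_k|\le C_1$.

Let $M\ge C_1+1$ be a large absolute constant, fixed below. We may assume $|\nabla\psi(0)|>M$. Let $l$ be the least index such that $|m_k|>M$ for all $k\ge l$. Then $l\ge2$ and
\begin{equation}\label{mk}
M<|m_k|\le M+C_1(k-l+1),\qquad k\ge l .
\end{equation}
The function $\psi-m_k\cdot x$ vanishes at the origin, and its gradient has mean zero in $\mathcal A_k$. So its norm $\|\cdot\|_{B_{2r_k}}$ is at most $Cr_k\|\nabla^2\psi\|_{L^2(B_{2r_k})}$. Consequently
\begin{equation}\label{psik}
\|\psi\|_{B_{r_k}}\le Cr_k|m_k|,\qquad k\ge l .
\end{equation}

Let $k\ge l$ and $E_k=K\cap\{r_k/4\le|x|\le r_k\}$. The function $|m_k|^{-2}m_k\cdot(m_k-\nabla\psi)$ has mean zero in $\mathcal A_k$, and it is an $H^1$-limit of smooth functions equal to one near $E_k$. Multiplying it by a cut-off supported in $\mathcal A_k$, we find
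\[
\cp(E_k;B_{4r_k})\le Ce_k|m_k|^{-2}.
\]
Lemma \ref{capacity} provides $\xi_k\in C_c^\infty(B_{4r_k};\R^2)$ such that $T_{\xi_k}$ is flat on $E_k$ and $\|\nabla^2\xi_k\|_2^2\le Ce_k|m_k|^{-2}$. We fix $M$ so large that the last quantity is at most $\varepsilon_0$.

Put $\vartheta_k=\vartheta_{B_{r_k}}$ and $\sigma_k=\vartheta_k\circ T_{\xi_k}$. By \eqref{corr}, $\sigma_k$ is flat on $K$, and $\sigma_k-\vartheta_k$ is supported in $\mathcal A_k$. By \eqref{corr} and \eqref{psik},
\[
\big\|\nabla^2\big(\psi(\sigma_k-\vartheta_k)\big)\big\|_2\le Ce_k^{1/2},\qquad\|\nabla(\psi\sigma_k)\|_2\le Cr_k|m_k| .
\]
Note that the factor $|m_k|$ has cancelled in the first bound. The function $\psi\sigma_k$ is an $H^2$-limit of elements of $\T$ supported in $B$, so it is an admissible test function. This gives
\begin{equation}\label{err}
\big|(\Delta\psi,\Delta(\psi\vartheta_k))\big|\le C(e_k+r_k|m_k|).
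\end{equation}

For smooth $\psi$ one has Miranda's identity
\[
\psi\Delta^2\psi=2|\nabla^2\psi|^2-(\Delta\psi)^2-\Delta\big(|\nabla\psi|^2-\psi\Delta\psi\big).
\]
Multiply it by $\vartheta_k$, integrate, and use \eqref{theta}. With $p_k=\int\varrho_k(|\nabla\psi|^2-\psi\Delta\psi)\dd x$, we obtain
\[
(\Delta\psi,\Delta(\psi\vartheta_k))=\int\vartheta_k\big(2|\nabla^2\psi|^2-(\Delta\psi)^2\big)\dd x+c_0(p_{k+1}-p_k).
\]
By density this holds for all $\psi\in H^2(B)$. The integral is non-negative in two dimensions, so \eqref{err} yields
\[
p_{k+1}\le p_k+C(e_k+r_k|m_k|),\qquad k\ge l .
\]
By \eqref{mk} and \eqref{psik}, $p_l\le C$ and $\sum_{k\ge l}r_k|m_k|\le C$. Hence $p_k\le C$ for all $k\ge l$. Finally $p_k\to|\nabla\psi(0)|^2$, because $\psi(x)=O(|x|)$ and $\|\Delta\psi\|_{L^2(B_{r_k})}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{agmon}]
Write $v=\nabla^\perp\psi$, and apply Proposition \ref{local} at every point of $\Omega$, with $F$ a rotation of $A_2v$. Since the constant does not depend on $\Omega$, scaling gives
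\[
\|v\|_\infty\le C\big(r^{-1}\|v\|_2+\|\nabla v\|_2+r\|A_2v\|_2\big),\qquad r>0 .
\]
Now use $\|\nabla v\|_2^2\le\|v\|_2\|A_2v\|_2$ and optimize in $r$.
\end{proof}

\section{The resolvent estimate}

Throughout this section $\lambda\in\Sigma_{\theta+\pi/2}$ and $|\lambda|=1$, until the scaling is undone at the end. Constants may depend on $\theta$. We abbreviate
\[
[\psi]=\sup_{x\in\R^2}\|\nabla\psi\|_{H^1(B(x,1))}.
\]
The sets $E_j$ in the following lemma need not be connected.

\begin{lem}[Maximum principle for the stream function]\label{maxp}
For each $N\ge0$ there are constants $L_N\ge100$ and $C_N$ with the following property. Let $E_0,\dots,E_N$ be non-empty closed sets at mutual distance at least $2L_N$, with $\R^2\setminus E_0$ bounded. Let $\T_E$ be the space of smooth functions that vanish near $E_0$ and are constant near each $E_j$, and let $X_E$ be its closure in $H^2$. Suppose that $\phi$ vanishes on $E_0$, is constant on each $E_j$, and satisfies $\|\nabla\phi\|_\infty\le1$. Then the solution $\psi\in X_E$ of
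\[
a(\psi,\eta)=(\nabla\phi,\nabla\eta),\qquad\eta\in\T_E,
\]
satisfies $\|\lambda\psi-\phi\|_\infty+[\psi]\le C_N$.
\end{lem}

\begin{proof}
The solution exists by the Lax--Milgram theorem. We write $L=L_N$ and fix its value at the end. The constants $C$ do not depend on $L$ or $N$. Let $d$ be the distance to $\bigcup E_j$. Take a smooth function $\chi$ with $0\le\chi\le1$, $\chi=0$ near $\{d\le1\}$, $\chi=1$ near $\{d\ge2\}$, and $|\nabla\chi|+|\nabla^2\chi|\le C$. If $u$ is constant on each $E_j$, let $u^*$ be the function on $\{d<10\}$ that equals $u|_{E_j}$ within distance $10$ of $E_j$.

The function $\tilde\phi=\chi\,(\varrho*\phi)+(1-\chi)\phi^*$ belongs to $\T_E$, and $|\tilde\phi-\phi|+|\nabla\tilde\phi|+|\nabla^2\tilde\phi|\le C$. Thus $w=\psi-\tilde\phi/\lambda\in X_E$ solves
\begin{equation}\label{w}
a(w,\eta)=(g,\Delta\eta)\quad(\eta\in X_E),\qquad g=\tilde\phi-\phi-\lambda^{-1}\Delta\tilde\phi,\qquad|g|\le C .
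\end{equation}
Put $M=\|w\|_\infty$, which is finite because $w\in H^2$, and set
\[
\mu=L+M(\log L)^{-1/2}.
\]

\medskip\noindent\emph{Step 1. The boundary layer.}
Let $x_0\in E_j$ and $\zeta=\zeta_L(\cdot-x_0)$. The support of $\zeta$ meets no other $E_i$, so $\zeta^4(w-w(x_0))\in X_E$. Apply Lemma \ref{cacc} to $w-w(x_0)$ and use \eqref{logcut}. This bounds the $L^2$-norms of $\Delta w$ and $\nabla w$ in $B(x_0,10)$ by $C\mu$. The interior estimate for the Laplacian and the Sobolev inequality then give
\begin{equation}\label{layer}
\|w-w^*\|_{L^\infty(B(x_0,5))}+\|\nabla w\|_{H^1(B(x_0,5))}\le C\mu .
\end{equation}

\medskip\noindent\emph{Step 2. A harmonic function.}
By \eqref{w}, the function $h=\lambda w-\Delta w+g$ satisfies
\begin{equation}\label{h}
(h,\Delta\eta)=0,\qquad\eta\in\T_E .
\end{equation}
In particular $h$ is harmonic in $\{d>0\}$. The mean value property and \eqref{layer} show that $|h-\lambda w^*|\le C_2\mu$ in $\{1\le d\le3\}$. So $\tilde h=\chi h+(1-\chi)\lambda w^*$ is smooth on $\R^2$ and satisfies $|\tilde h-\lambda w^*|\le C_2\mu$ in $\{d\le3\}$.

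Let $k=\operatorname{Re}\tilde h$. Let $I\subset\R$ be the union of the $N+1$ closed intervals of radius $C_2\mu$ centred at the numbers $k|_{E_j}$. One of these centres is $0$. Choose a smooth function $\Phi$ with $\Phi(0)=0$, $\Phi'=0$ on $I$, and $\Phi'>0$ outside $I$. Then $\Phi(k)\in\T_E$, and its gradient is supported in $\{d\ge3\}$, where $\tilde h=h$. The real part of \eqref{h} with $\eta=\Phi(k)$ reads
\[
\int\Phi'(k)|\nabla k|^2\dd x=0 .
\]
Thus $\Phi(k)\equiv0$, which means that $k$ takes its values in the component of $I$ containing $0$. The imaginary part is treated in the same way. Hence $|\tilde h|\le C(N+1)\mu$ everywhere. Since $\tilde h=\lambda w^*$ on each $E_j$, we deduce from \eqref{layer} that
\begin{equation}\label{hw}
|w|\le C(N+1)\mu\quad\text{in }\{d\le3\},\qquad|h|\le C(N+1)\mu\quad\text{in }\{d\ge1\}.
\end{equation}

\medskip\noindent\emph{Step 3. Conclusion.}
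In $\R^2$ we have
\[
(\lambda-\Delta)(\chi w)=\chi(h-g)-2\dv(w\nabla\chi)+w\Delta\chi .
\]
The kernel of $(\lambda-\Delta)^{-1}$ and its gradient have $L^1$-norms at most $C$. With \eqref{hw}, this yields
\[
M\le C(N+1)\big(L+M(\log L)^{-1/2}\big).
\]
Choose $L$ so that $C(N+1)(\log L)^{-1/2}\le1/2$. Then $M\le C_N$, and $\lambda\psi-\phi=\lambda w+\tilde\phi-\phi$ is bounded as claimed. The norm $\|\nabla w\|_{H^1(B(x,1))}$ is bounded by \eqref{layer} if $d(x)\le4$. If $d(x)>4$, it is bounded by Lemma \ref{cacc}, applied with a cut-off that equals one in $B(x,2)$ and is supported in $B(x,4)$.
\end{proof}

\begin{prop}[Existence and local energy]\label{energy}
Let $D<\infty$, and let $f=\nabla^\perp\phi\in L^\infty_\sigma$ with $\|f\|_\infty\le1$. Then \eqref{weak} has a solution $\psi$, and $[\psi]\le C(1+D)$. If there are $N<\infty$ holes and $\delta\ge2L_N$, then also $[\psi]\le CC_N$.
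\end{prop}

\begin{proof}
Choose the origin so that $K'\subset\{|x|\le D\}$. For large $m$ put
\[
K_0^m=K_0\cup\{|x|\ge m\},\qquad\T_m=\T\cap C_c^\infty(B_m),\qquad\phi_m=\vartheta_{B_m}\phi .
\]
Then $\|\nabla\phi_m\|_\infty\le C$. By Lemma \ref{space}, $\phi_m$ vanishes on $K_0^m$ and is constant on each hole. Let $\psi_m$ be the element of the $H^2$-closure of $\T_m$ that satisfies $a(\psi_m,\eta)=(\nabla\phi_m,\nabla\eta)$ for all $\eta\in\T_m$. We estimate it uniformly in $m$.

\medskip\noindent\emph{Separated holes.}
Suppose that $N<\infty$ and $\delta\ge2L_N$. With $E_0=K_0^m$ and $E_j=K_j$ we have $\T_E=\T_m$. Lemma \ref{maxp} gives $\|\lambda\psi_m-\phi_m\|_\infty+[\psi_m]\le CC_N$.

\medskip\noindent\emph{General holes.}
Put $\rho=\max(D,L_1)$ and $B=B_{8\rho}$, and let $m>16\rho$. We distinguish two cases.
\begin{itemize}
\item[(a)] If $K_0\cap\overline B=\emptyset$, take the two sets $E_0=K_0^m$ and $E_1=\overline{B_\rho}$, and let $\beta(\eta)$ be the mean of $\eta$ over $B$.
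\item[(b)] If $K_0\cap\overline B\ne\emptyset$, take the single set $E_0=K_0^m\cup\overline{B_\rho}$, and let $\beta(\eta)=0$.
\end{itemize}
In both cases $\T_E\subset\T_m$. Define $P\eta=\vartheta_B\,(\eta-\beta(\eta))$. Since $\vartheta_B=1$ in $B_{3\rho}$, we have
\begin{equation}\label{P}
\eta-P\eta\in\T_E,\qquad\|\nabla P\eta\|_{H^1}\le C\|\nabla\eta\|_{H^1},\qquad\eta\in\T_m .
\end{equation}
The inequality follows from the Poincar\'e inequality in case (a). In case (b) it follows from \eqref{poin} in $B_{16\rho}$, because $K_0$ meets every circle $|x|=s$ with $s\ge8\rho$.

In both cases $|P\phi_m|\le C\rho$ and $|\nabla P\phi_m|\le C$. The function $\phi^0=\phi_m-P\phi_m$ vanishes on $E_0$ and is constant on $\overline{B_\rho}$. Let $\psi^0\in X_E$ be the solution given by Lemma \ref{maxp} for the datum $\phi^0$, so that
\[
\|\lambda\psi^0-\phi^0\|_\infty+[\psi^0]\le C .
\]
By \eqref{P}, the difference $z=\psi_m-\psi^0$ satisfies
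\[
a(z,\eta)=(\nabla P\phi_m,\nabla\eta)+(\nabla\phi^0,\nabla P\eta)-a(\psi^0,P\eta),\qquad\eta\in\T_m .
\]
All integrals on the right extend over $B$, which is covered by $C\rho^2$ unit discs. So the right-hand side is at most $C\rho\|\nabla\eta\|_{H^1}$ in modulus. Letting $\eta$ tend to $z$, we get $\|\nabla z\|_{H^1}\le C\rho$. Therefore $[\psi_m]\le C(1+D)$. Moreover,
\[
\lambda\psi_m-\phi_m=(\lambda\psi^0-\phi^0-P\phi_m)+\lambda z,
\]
where the first summand is bounded by $C\rho$ and the second has Dirichlet norm at most $C\rho$.

\medskip\noindent\emph{The limit.}
If $K_0\ne\emptyset$, all $\psi_m$ vanish at a fixed point. If $K_0=\emptyset$, we subtract the constant $\psi_m(0)$, which belongs to $X^2$. In either case a subsequence converges weakly in $H^2_{\loc}$ to some $\psi\in X^2$. The equation and the bounds pass to the limit, and the last decomposition shows that $\lambda\psi-\phi\in Y$.
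\end{proof}

\begin{proof}[Proof of Theorems \ref{finite} and \ref{general}]
Let $|\lambda|=1$ and $\|f\|_\infty\le1$. By Proposition \ref{energy} and Lemma \ref{unique} there is exactly one solution $v=\nabla^\perp\psi$. Proposition \ref{local}, with $F=\nabla\phi-\lambda\nabla\psi$, gives $\|v\|_\infty\le C(1+[\psi])$. In particular $v\in L^\infty_\sigma$.

We now undo the scaling. The first bound of Proposition \ref{energy} becomes \eqref{main2}. If there are $N$ holes, the second bound gives $\|\lambda R(\lambda)\|\le CC_N$ whenever $\delta|\lambda|^{1/2}\ge2L_N$. For the remaining $\lambda$ we have $D|\lambda|^{1/2}\le2L_ND/\delta$, and \eqref{main2} applies. This proves \eqref{main1}. For a simply connected domain $N=0$ and $D=0$. For the complement of a connected compact set $N=1$ and $\delta=\infty$. In these cases the constant depends only on $\theta$.

Let $\psi_\lambda$ and $\psi_{\lambda'}$ solve \eqref{weak} with the same $\phi$ and with parameters $\lambda$ and $\lambda'$. Then $\psi_\lambda-\psi_{\lambda'}$ satisfies the equation in \eqref{weak} with parameter $\lambda$ and datum $(\lambda'-\lambda)\psi_{\lambda'}$. It also satisfies the growth condition, because $\lambda\psi_\lambda-\lambda'\psi_{\lambda'}\in Y$. So Lemma \ref{unique} gives the resolvent identity, and it also shows that $R(\lambda)$ is injective. Hence $R(\lambda)=(\lambda-A)^{-1}$ for a closed operator $A$ on $L^\infty_\sigma$.

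For $t\in\Sigma_\theta$ and $\theta<\theta'<\pi/2$, the semigroup is given by the Dunford integrals
\[
S(t)=\frac1{2\pi i}\int e^{t\lambda}R(\lambda)\dd\lambda,\qquad AS(t)=\frac1{2\pi i}\int\lambda e^{t\lambda}R(\lambda)\dd\lambda,
\]
taken along the boundary of $\Sigma_{\theta'+\pi/2}\setminus\{|\lambda|\le1/|t|\}$ with the arc passing through $1/|t|$ and the rays $\arg\lambda=\pm(\theta'+\pi/2)$. On the rays, $\operatorname{Re}(t\lambda)\le-c|t\lambda|$. Holomorphy and the semigroup law follow from the resolvent identity as in \cite[Chapter 2]{Lu}. Inserting \eqref{main2} gives \eqref{main3}, and inserting \eqref{main1} shows that $S(t)$ is bounded in $\Sigma_\theta$.
\end{proof}

\section{Optimality}

We construct a long channel in which a bounded force produces a net flux of order one, and we make this flux pass through a narrow gap. For a large integer $n$ define two interlocking combs
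\begin{align*}
\Gamma_n^0&=\big(\{-1\}\times[0,n]\big)\cup\bigcup_{j\text{ even}}\big([-1,n]\times\{j\}\big)\cup\big([n,n+1-\tfrac1n]\times\{0\}\big),\\
\Gamma_n^1&=\big(\{n+1\}\times[0,n]\big)\cup\bigcup_{j\text{ odd}}\big([0,n+1]\times\{j\}\big),
\end{align*}
where $0\le j\le n$. They are disjoint trees, so $\Gamma_n=\Gamma_n^0\cup\Gamma_n^1$ has connected complement. The point $x_*=(n+1,0)\in\Gamma_n^1$ is at distance $1/n$ from $\Gamma_n^0$.

\begin{lem}[Flux through a gap]\label{comb}
Let $n$ be large, and let $\Omega$ be an exterior domain with $K\cap B_{2n}=\Gamma_n$. There is a non-zero $f\in C^\infty_{c,\sigma}$ such that $\|R(1)f\|_\infty\ge cn\|f\|_\infty$, where $c>0$ is absolute.
\end{lem}

\begin{proof}
We take $\lambda=1$, so that $a$ is the inner product of $H^1_{0,\sigma}$ written in terms of stream functions. For $v=\nabla^\perp\psi\in H^1_{0,\sigma}$ put $\mathcal F(v)=\psi|_{\Gamma_n^1}-\psi|_{\Gamma_n^0}$. This is a continuous linear functional, and
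\begin{equation}\label{gap}
|\mathcal F(v)|\le\|v\|_\infty/n .
\end{equation}

We first construct a field of flux one. Let $d_1$ be the distance to $\Gamma_n^1$, and let $d_0$ be the distance to $\Gamma_n^0\cup\{d_1\ge1\}$. If $p\in\Gamma_n^0$, $p'\in\Gamma_n^1$ and $|p-p'|<1$, then $p$ lies on the last segment in the definition of $\Gamma_n^0$, and $|p-p'|\ge|p-x_*|\ge1/n$. It follows that
\[
d_0(x)+d_1(x)\ge c\min\big(1,n^{-1}+|x-x_*|\big).
\]
Let $\tilde d_0$ and $\tilde d_1$ be the regularized distances of \cite[Chapter VI]{St}. They are comparable to $d_0$ and $d_1$, and $|\nabla^j\tilde d_i|\le C_jd_i^{1-j}$. Put $\omega_0=\Phi(\tilde d_0/(\tilde d_0+\tilde d_1))$, where $\Phi$ is smooth, $\Phi=0$ on $[0,1/3]$ and $\Phi=1$ on $[2/3,1]$. Then $\omega_0\in\T$ is supported in $B_{2n}$, it has $\mathcal F(\nabla^\perp\omega_0)=1$, and $|\nabla^j\omega_0|\le C(d_0+d_1)^{-j}$ for $j=1,2$. Hence $a(\omega_0,\omega_0)\le C_3^2n^2$, with an absolute constant $C_3\ge1$.

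Let $\nabla^\perp\omega$ be the element of $H^1_{0,\sigma}$ of least norm with flux one. It is real, and it is orthogonal to the kernel of $\mathcal F$. Thus
\begin{equation}\label{dual}
a(\omega,\omega)\le C_3^2n^2,\qquad a(\psi,\omega)=\mathcal F(v)\,a(\omega,\omega)\quad\text{for all }v=\nabla^\perp\psi\in H^1_{0,\sigma}.
\end{equation}

Next we choose the force. Fix a real $\beta\in C_c^\infty(0,1)$ whose distance in $L^2(0,1)$ from $s\mapsto s-1/2$ is at most $1/(4C_3)$. Take $\alpha\in C_c^\infty(0,n)$ with $0\le\alpha\le1$, $\alpha=1$ on $[1,n-1]$ and $|\alpha'|\le2$. Put
\[
\phi(x)=\sum_{j=0}^{n-1}(-1)^j\alpha(x_1)\beta(x_2-j),\qquad f=\nabla^\perp\phi .
\]
Then $f\in C^\infty_{c,\sigma}$ and $\|f\|_\infty\le C$. For almost every $x_1\in(0,n)$, the derivative $\partial_2\omega$ vanishes at $x_2=j$ and at $x_2=j+1$. Therefore
\[
-\int_j^{j+1}\big(x_2-j-\tfrac12\big)\partial_2^2\omega\dd x_2=\int_j^{j+1}\partial_2\omega\dd x_2=(-1)^j .
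\]
We write $(\nabla\phi,\nabla\omega)=(\partial_1\phi,\partial_1\omega)-(\phi,\partial_2^2\omega)$ and replace $\beta(s)$ by $s-1/2$ in the second term. Since $\|\partial_1\phi\|_2\le Cn^{1/2}$, we obtain for large $n$
\[
(\nabla\phi,\nabla\omega)\ge n(n-2)-\frac n{4C_3}\|\nabla^2\omega\|_2-Cn^{1/2}\|\nabla\omega\|_2\ge\frac{n^2}2 .
\]
For $v=R(1)f=\nabla^\perp\psi$, the left-hand side equals $a(\psi,\omega)$. So \eqref{dual} gives $\mathcal F(v)\ge1/(2C_3^2)$, and \eqref{gap} gives $\|v\|_\infty\ge n/(2C_3^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) Let $n$ be the integer part of $D_0\lambda^{1/2}/4$, and let $K=\lambda^{-1/2}\Gamma_n$. Then $D\le D_0/2$, and the lower bound follows from Lemma \ref{comb} by scaling. To obtain a smooth example, exhaust $\Omega$ by smooth exterior domains with two holes. The solutions for the fixed datum $f$ converge in $H^1$, because they are Galerkin approximations. The $L^\infty$-norm is lower semicontinuous under this convergence, so the bound persists with $c/2$ in place of $c$.

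(ii) The discs $B^j=B((2^{-j},0),2^{-j-2})$, $j\ge1$, are disjoint. Place in $B^j$ the image of $\Gamma_{n_j}$ under the dilation and translation that take $B_{2n_j}$ onto $B^j$. Let $K$ be the union of these images and the origin. It is compact and has connected complement. Put $\lambda_j=(2^{j+3}n_j)^2$. By Lemma \ref{comb} and scaling,
\[
\|\lambda_jR(\lambda_j)\|\ge cn_j=c\,2^{-j-3}\lambda_j^{1/2}.
\]
It suffices to choose $n_j$ so large that $\kappa(\lambda_j)\le4^{-j}$.

For $\kappa(\lambda)=\lambda^{-1/2}$ this shows that \eqref{sect} fails, already for data in $C^\infty_{c,\sigma}$. For such data the $L^2$-theory gives $R(\lambda)f=\int_0^\infty e^{-\lambda t}S(t)f\dd t$ when $\lambda>0$. Hence $\|S(t)\|$ is unbounded on $(0,\infty)$. By \eqref{main3}, it must be unbounded on $(0,1)$.
\end{proof}

\begin{rems}
(i) In an exterior $C^3$-domain, the resolvent of \cite{Abe} is obtained from the $L^2$-resolvent by approximating $f$ boundedly and almost everywhere by fields in $C^\infty_{c,\sigma}$; see \cite[Lemma 2.2]{Abe}. The bounds in the proof of Proposition \ref{energy} are uniform along such a sequence. By Lemma \ref{unique}, the limit is therefore our $R(\lambda)f$, and the two operators coincide.

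(ii) For $K=\Gamma_n$ the ratio $D/\delta$ is comparable to $n^2$. Thus, already for $N=2$, the factor $D/\delta$ in \eqref{main1} cannot be replaced by anything of smaller order than $(D/\delta)^{1/2}$. We have not determined the best exponent between $1/2$ and $1$, nor the best dependence on $N$.
\end{rems}

\end{document}
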